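\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\def\rH{{\mathrm H}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\Ql{{\mathbb Q_\ell}}
\def\df{\operatorname{def}}

\title{On Manin's conjecture for Fano hypersurface fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count rational points on general Fano hypersurfaces over $\FF_q(t)$ in large characteristic. Every Fano degree is allowed, including index one and two. We prove an asymptotic formula with a power saving for the points with a prescribed general value at one place. It follows that, after a finite extension of constants, rational points are Zariski dense and satisfy the lower bound predicted by Manin's conjecture. The proof combines a weighted compactification of the space of sections, a Lefschetz theorem, and a sieve over bubbling curves.
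\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of dimension $n\ge3$ and degree $2\le e\le n+1$ over a global field. It is a Fano variety of index $r=n+2-e$. If $X$ has a rational point, Manin's conjecture \cite{FMT,BM,Peyre} predicts that the number of points of anticanonical height at most $B$, outside a thin set, grows linearly in $B$. Even potential density of rational points is unknown in general. The hardest case is $r=1$: over $\mathbb C$ these hypersurfaces are birationally superrigid \cite{dF}, so they have no conic bundle or other Mori fibration from which to construct points.

Over a function field, rational points are sections of a fibration, and one may try to count them through the cohomology of the space of sections \cite{EV}. Das, Lehmann, Tanimoto and Tosteson did this for split quartic del Pezzo surfaces \cite{DLTT}, and Tanimoto extended their homological sieve to certain quartic del Pezzo fibrations \cite{Tan1}. Both papers describe the space of sections by linear algebra over an explicit base. No such description is available for hypersurfaces of high degree. We develop a sieve that does not need one.

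\subsection{The main results}
Let $\mathcal P$ be the parameter space over $\mathbb Z$ of smooth hypersurfaces of degree $e$ in $\PP^{n+1}$. Proposition~\ref{prop:general} defines a dense open subset $\mathcal U\subset\mathcal P$ by conditions on rational curves of low degree.

A point of $\PP^{n+1}(\FF_q(t))$ is given by a vector of coprime polynomials. If this vector has degree $d$, the anticanonical height is $q^{rd}$. Let $\mathsf N(U,B)$ be the number of points of $U(\FF_q(t))$ of height at most $B$.

\begin{theo}\label{theo:main}
For every $h\ge0$ there is a constant $p_0=p_0(n,h)$ with the following property. Let $X\in\mathcal U(\FF_{q_0}(t))$ be defined by a form whose coefficients are polynomials of degree at most $h$, and assume that the characteristic is at least $p_0$. Then there is a finite extension $\FF_q/\FF_{q_0}$ such that
\[
\liminf_{B\to\infty}\frac{\mathsf N(U,B)}{B}>0
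\]
for every nonempty open subset $U\subset X_{\FF_q(t)}$. In particular, $X(\FF_q(t))$ is Zariski dense.
\end{theo}

Taking $h=0$, a general Fano hypersurface over $\overline{\FF}_p$, with $p$ large, contains a Zariski dense set of rational curves that are all defined over one finite field.

Theorem~\ref{theo:main} comes from an asymptotic formula. Write the equation of $X$ as $F=\sum_{i\le h}t^iF_i$ and put $X_\infty=\{F_h=0\}$. An \emph{anticanonical conic} is an integral rational curve of anticanonical degree $2$. These are the conics if $r=1$ and the lines if $r=2$; there are none if $r\ge3$.

\begin{theo}\label{theo:asymptotic}
There are positive constants $p_0,\mathsf c,\mathsf C$, depending only on $n$ and $h$, with the following property. Let $X$ be defined over $\FF_q(t)$, in characteristic at least $p_0$, with $X_\infty\in\mathcal U$. There is a closed subset $V'\subsetneq X_\infty$ of degree at most $\mathsf C$ such that the following holds.

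Let $a\in X_\infty(\FF_q)\setminus V'$ lie on no anticanonical conic defined over $\FF_q$, and let $M_d$ be the space of sections of degree $d$ with value $a$ at $\infty$. Then
\[
\#M_d(\FF_q)=q^{rd}\big(\mathsf Q(d)+O(q^{\mathsf C-\mathsf cd})\big),
\]
where $\mathsf Q$ is a quasi-polynomial whose degree and period are bounded in terms of $n$. The implied constant depends only on $n$ and $h$.
\end{theo}

The condition on $a$ excludes the thin set of points lying on anticanonical conics defined over $\FF_q(t)$.

\begin{rema}
These results fall short of the full conjecture. One expects $\mathsf Q$ to be the constant given by Peyre's Tamagawa measure. We do not identify $\mathsf Q$, and we do not prove that it is bounded. For Theorem~\ref{theo:main} it suffices to show that it is nonzero.
\end{rema}

\subsection{The method of proof}
There are three ingredients.

\subsubsection*{A weighted compactification}
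We compactify $M_d$ by rescaling the base near $\infty$. The boundary consists of rational curves on $X_\infty$ through the general point $a$, together with base points. Apart from a locus of codimension proportional to $d$, the insufficiently free curves form disjoint closed sets indexed by the anticanonical conics through $a$. Frobenius fixes none of these sets.

\subsubsection*{A Lefschetz theorem}
Choose $k$ points of the base, with $k$ a small multiple of $d$. Using Artin vanishing, we show that the low degree homology of the space of sections is carried by sections that break off a free rational curve at one of these points. The only error comes from the closed sets above, so Frobenius has trace zero on it in each degree.

\subsubsection*{The sieve}
Letting the $k$ points move gives an inclusion-exclusion identity for the numbers $\#M_d(\FF_q)$. Its kernel is an Euler product depending on the section. The Riemann hypothesis for curves lets us remove this dependence, and a linear recurrence remains.

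\subsection{Related work}

\subsubsection*{Hypersurfaces}
The circle method counts curves on hypersurfaces whose dimension is large compared with the degree \cite{BV,BS}. Hase-Liu recently reduced the number of variables to a quadratic function of the degree \cite{HL}. Over $\mathbb C$, Riedl and Yang showed that spaces of rational curves on general hypersurfaces of index at least $3$ have the expected dimension \cite{RY}. Potential density for quartic threefolds over number fields is due to Harris and Tschinkel \cite{HT}.

\subsubsection*{Spaces of sections}
Exponential Betti bounds play the same role here as in \cite{DLTT,FHL,Tan1}. Our use of adjoint divisors follows \cite{HTT,LT}, and Proposition~\ref{prop:structure} is a positive characteristic relative of the results on non-free sections in \cite{LRT}. See \cite{Glas,Tan2} for upper bounds on del Pezzo surfaces. Over $\mathbb C$, Beraldo determined the homotopy type of spaces of spheres in rationally connected varieties after stabilization \cite{Beraldo}.

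\subsubsection*{Borrowed tools}
The rescaling action is familiar from zastava spaces \cite{FM}. Our local models are those of Grinberg--Kazhdan and Drinfeld \cite{GK,Drinfeld}. The Lefschetz theorem can be viewed as a cohomological form of Mori's bend-and-break.

\section{Preliminaries}

\noindent{\bf Notation:}
We write $\Bbbk$ for an algebraically closed field, of characteristic $p$ when this is positive. Cohomology is geometric \'etale cohomology, with $\ell\ne p$. Constants $\mathsf C,\mathsf c$ and implied constants depend only on $n$ and $h$, unless other parameters are present. Real numbers used as degrees are rounded down. A map $s$ from $\PP^1$ is \emph{$m$-free} if $\rH^1(s^*T(-m))=0$; for a section, $T$ is the relative tangent bundle.

We use the following facts from \cite[\S4]{BBD}. The subcategory ${}^pD^{\ge D}$ is preserved by $R\iota_*$ for an immersion $\iota$ and by $R\pi_!$ for an affine morphism $\pi$. Restriction to the zero locus of one function lowers $D$ by at most one. If $A\in{}^pD^{\ge D}$ and $S$ is closed, then $\rH^i_S(A)=0$ for $i<D-\dim S$.

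\subsection{Degrees and Betti numbers}

\begin{lemm}\label{lemm:betti}
Let $Y$ be defined by $O(d)$ equations of degree $O(1)$ in $O(d)$ variables.
\begin{enumerate}
\item The components of $Y$, and those of the closure of a coordinate projection of $Y$, have total degree at most $\mathsf C^d$.
\item The compactly supported Betti numbers of $Y$ have sum at most $\mathsf C^d$. This remains true if we require $O(1)$ monic polynomials, whose coefficients are among the coordinates, to be squarefree or to have no common root with other such polynomials. It also remains true with coefficients in the sign local system of one of the squarefree polynomials.
\end{enumerate}
\end{lemm}

\begin{proof}
Part (1) is B\'ezout's theorem, and the first claim in (2) is \cite[Theorem 12]{Katz}. Coprimality is witnessed by a B\'ezout identity with coefficients of degree $O(d)$, and the witnesses form an affine bundle.

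For a squarefree polynomial $P$, consider the affine quadric $\mathrm{Tr}(g^2)=1$ in $\Bbbk[t]/(P)$. Its compactly supported cohomology consists of the trivial character and the sign character. Moreover, $\mathrm{Tr}(g^2)$ is the coefficient of $t^{\deg P-1}$ in $g^2P'\bmod P$. We conclude by applying the previous bound to this quadric bundle.
\end{proof}

Degree bounds give a substitute for generic smoothness.

\begin{lemm}\label{lemm:sard}
Let $Z\subset\mathbb A^N_\Bbbk$ be integral, and let $\varphi_1,\dots,\varphi_m$ be ratios of linear forms that are algebraically independent on $Z$. Their differentials have generic rank at least $m-\log_p\deg Z$.
\end{lemm}

\begin{proof}
Complete the $\varphi_i$ by coordinates to a transcendence basis, generating a field $L$. B\'ezout's theorem gives $[\Bbbk(Z):L]\le\deg Z$. Hence $\dim\Omega_{\Bbbk(Z)/L}\le\log_p\deg Z$.
\end{proof}

\subsection{Non-archimedean balls}
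Let $\mathbb K$ be an algebraically closed complete valued extension of the trivially valued field $\Bbbk$. We use Berkovich's cohomology \cite{Ber93} with $\FF_\ell$-coefficients. Balls are open and are taken for the maximum norm.

\begin{lemm}\label{lemm:balls}
Let $\mathcal G$ be a bounded complex on a locally closed subset $S\subset\mathbb A^{N,\mathrm{an}}_{\mathbb K}$, and fix $\rho>0$. Suppose that $\rH^i_c(S\cap\mathsf B,\mathcal G)=0$ for $i>i_0$ and every ball $\mathsf B$ of radius $\rho$, over every algebraically closed complete extension of $\mathbb K$. Then $\rH^i_c(S,\mathcal G)=0$ for $i>i_0$.
\end{lemm}

\begin{proof}
The set of $(x,c)\in S\times\mathbb A^N$ with $|x-c|<\rho$ is the product of $S$ and a ball. Its cohomology is therefore that of $S$, shifted by $2N$. Projection to $\mathbb A^N$ shows that this cohomology vanishes above degree $i_0+2N$.
\end{proof}

\begin{lemm}\label{lemm:disc}
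Let $\mathfrak L\subset\mathbb A^N_\Bbbk$ be closed, and let $u$ be a regular function on $\mathfrak L$ that is invertible on an open subset $U$. There is a constant $\Lambda$, bounded in families of finite type over $\mathbb Z$, with the following property. Suppose that $x\in U(\mathbb K)$ has integral coordinates and $|u(x)|<\rho^\Lambda$, where $0<\rho\le1$. Then there is a map $\phi$ from the closed unit disc to $\mathfrak L$ such that
\[
\phi(1)=x,\quad u(\phi(0))=0,\quad |\phi-x|<\rho,\quad |u\circ\phi|\le|u(x)|,
\]
and $\phi$ maps the punctured disc into $U$.
\end{lemm}

\begin{proof}
Choose smooth alterations of the components of $\overline U$ on which the complement of $U$ has strict normal crossings \cite{dJ}. By Noetherian induction, the multiplicities of $u$ can be bounded in families. Lift $x$. On the residue polydisc of the lift, $u$ is a unit times $\prod z_i^{a_i}$ with $\sum a_i\le\Lambda$. Some $i$ with $a_i>0$ has $|z_i(x)|<\rho$. Multiply this coordinate by the parameter of the disc and keep the others fixed.
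\end{proof}

\section{Fano hypersurfaces}

\subsection{Curves of low degree}
For $y\in X$, let $R_\delta(y)$ be the space of two-pointed genus zero stable maps of degree $\delta$ that send the first point to $y$. Let $\mathrm{ev}$ be evaluation at the second point. Consider the closed locus where the domain is reducible, or the map is not birational onto its image, or $\mathrm{ev}$ is not quasi-finite. We denote its image under $\mathrm{ev}$ by $\Xi_\delta(y)$.

\begin{prop}\label{prop:general}
There are a dense open subset $\mathcal U\subset\mathcal P$ and a closed subset $V$ of the universal hypersurface over $\mathcal U$, containing $\{x_0=0\}$ and nowhere dense in each fiber, with the following properties. Every $X\in\mathcal U(\Bbbk)$ is separably rationally connected, and for $y\in X\setminus V$:
\begin{enumerate}
\item every rational curve of degree at most $n+1$ through $y$ is free;
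\item if $r\delta\le n+1$, then $\dim\mathrm{ev}(R_\delta(y))\le r\delta-1$ and $\dim\Xi_\delta(y)\le r\delta-2$;
\item if $r\le2$, the universal anticanonical conic restricts to a connected finite \'etale cover of $X\setminus V$ of degree at least $2$.
\end{enumerate}
\end{prop}

\begin{proof}
By spreading out, it suffices to treat the geometric generic hypersurface in characteristic zero. Rational connectedness and (1) are standard \cite[V.2.13, II.3.11]{Kol96}.

For (2), consider chains of $l$ rational curves in $\PP^{n+1}$ of total degree $\delta\le n+1$, with a marked point at each end. We require the components to be birational onto distinct images. These chains form a family of dimension $n+1+(n+2)\delta-l$. Those spanning a $\PP^m$ have codimension at least $(n+1-m)(\delta-m)$.

A general hyperplane section of such a chain consists of $\delta$ points spanning a $\PP^{m-1}$. Its Hilbert function in degree $j\ge1$ is at least $\min(\delta,m+j-1)$. So the chain imposes at least
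\[
e\delta+1-\tbinom{\delta-m+1}{2}\ \ge\ e\delta+1-(n+1-m)(\delta-m)
\]
conditions on forms of degree $e$. Hence the chains on the generic $X$ that start at a general point form a family of dimension at most $r\delta-l$.

The image of a stable map contains such a chain between the marked points. If the map is reducible or not birational, then this chain has $l\ge2$, or it has smaller degree, or the marked points have the same image. The remaining stable maps form a family of dimension $r\delta-1$. This proves (2).

For (3), the family is irreducible by \cite[V.4.3]{Kol96} for lines and by \cite[Theorem 1.1]{Fur} for conics. A free anticanonical conic has trivial normal bundle, so evaluation is \'etale along it. If evaluation were birational, a divisor swept out by these curves would miss a general one. This is impossible because $\mathrm{Pic}(X)=\mathbb Z$.
\end{proof}

\subsection{Adjoint divisors}
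Let $H$ be the hyperplane class, and let $\widetilde Y$ denote a resolution of $Y$.

\begin{lemm}\label{lemm:adjoint}
Let $X$ be a smooth Fano hypersurface in characteristic zero. Let $Y\ne X$ be a general member of a covering family of subvarieties. Then $K_{\widetilde Y}+rH$ is effective. If $\dim Y\ge2$, it has positive Iitaka dimension.
\end{lemm}

\begin{proof}
Cut down the family so that evaluation is generically finite, and resolve it. The ramification divisor restricts to an effective divisor $R\sim K_{\widetilde Y}+rH$. The conormal bundle of a fiber is trivial, so the pullback of $\Omega_X$ has a nowhere vanishing section on $\widetilde Y\setminus R$.

Suppose that $\dim Y\ge2$ and $\kappa(R)=0$. Represent $rH$ by a general $\mathbb Q$-divisor that gives a terminal pair. By \cite{BCHM} and the base point free theorem, there is a birational contraction to a terminal variety $Y'$ that contracts $R$. After blowing up $\widetilde Y$ and enlarging $R$ accordingly, we may assume that $\widetilde Y\to Y'$ is a morphism.

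Let $S\subset Y'$ be a general complete intersection surface and let $\widetilde S$ be its preimage. Both are smooth. The divisor $R|_{\widetilde S}$ is effective, exceptional, and numerically equivalent over $S$ to $K_{\widetilde S}+rH$. If it is nonzero, it is negative on one of its components. That component is a $(-1)$-curve of $H$-degree zero, so we can contract it over both $S$ and $X$. Repeating this gives a smooth surface $S'$, generically finite onto its image in $X$, on which $R$ has been contracted to points.

Our section extends over these points, so $\rH^0(S',\Omega_X)\ne0$. On the other hand, $\rH^0(S',\Omega_{\PP^{n+1}})=0$ by the Euler sequence, and $\rH^1(S',\mathcal O(-e))=0$ by Kawamata--Viehweg vanishing. The conormal sequence of $X$ gives a contradiction.
\end{proof}

\begin{prop}\label{prop:bounded}
For every $\beta$ there are $m_0$ and $p_1$ with the following property. Every $X\in\mathcal U(\Bbbk)$ with $p\ge p_1$ has a proper closed subset $V_\beta\supset V$, of degree bounded in terms of $n$ and $\beta$, such that every integral $Y\subsetneq X$ of positive dimension and degree at most $\beta$, with $Y\not\subset V_\beta$, satisfies:
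\begin{enumerate}
\item $Y$ has a resolution on which $K_{\widetilde Y}+rH$ is effective;
\item $h^0(m_0(K_{\widetilde Y}+rH))\ge2$, unless $Y$ is an anticanonical conic;
\item a general point of $Y$ lies on at most one anticanonical conic contained in $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider first a general member of a covering family in characteristic zero. Statements (1) and (2) follow from Lemma~\ref{lemm:adjoint}, and from the degree of the canonical divisor when $Y$ is a curve. Anticanonical conics covering $Y$ are free on every resolution, so they have degree zero against $K_{\widetilde Y}+rH$. Hence they lie in fibers of the Iitaka fibration. The general fibers have Iitaka dimension zero, so they have dimension at most one by Lemma~\ref{lemm:adjoint}. This gives (3).

Now stratify the relative Hilbert scheme so that resolutions exist simultaneously and these properties are constant on strata. Let $V_\beta$ contain the loci swept out by the strata that do not cover $X$. Spreading out and Noetherian induction on $\mathcal U$ complete the proof.
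\end{proof}

\section{Geometry of the space of sections}

A nonzero vector of polynomials can be written as $gs$, with $g$ monic and $s$ primitive. We call $s$ its \emph{main curve} and the roots of $g$ its \emph{base points}.

\begin{rema}\label{rema:basepoints}
Suppose that $gs$ is a limit of primitive solutions, and that $b$ is a base point of multiplicity $\gamma$ over which the fiber lies in $\mathcal U$. The limiting stable map has a tree of rational curves of degree $\gamma$ attached at $s(b)$. If $r\gamma=1$, this tree is not free, so $s(b)\in V$. Consequently, when $s$ is fixed and not contained in $V$, such base points depend on at most $r\deg(g)/2$ parameters.
\end{rema}

\subsection{Rational curves in a fiber}
Let $X\in\mathcal U(\Bbbk)$. If $r\le2$, let $\mathcal H$ be the closure in the Hilbert scheme of the covering family of anticanonical conics. A \emph{lift} of $s:\PP^1\to X$ is a lift to the universal curve over $\mathcal H$. Its \emph{height} is the degree of the induced map to $\mathcal H$.

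\begin{prop}\label{prop:structure}
For every $\epsilon>0$ there are $\theta>0$, $\beta$ and $p_1$ such that the following holds for $p\ge p_1$ and $d$ large. Let $Z$ be an irreducible family of maps $\PP^1\to X$ of degree $d$ whose general member is not contained in $V_\beta$.
\begin{enumerate}
\item We have $\dim Z\le(r+\epsilon)d$.
\item Suppose that $\dim Z\ge(r-\theta)d$ and that no member is $\theta d$-free. Then $r\le2$, and every member not contained in $V$ has a lift of height at most $\epsilon d$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $0<\theta_1\ll\dots\ll\theta_n\ll\epsilon$, each small in terms of the next. Put $j_0=1$, $j_i=\theta_id$ and $\theta=\theta_1/2$. Implied constants in this proof depend only on $n$. We may assume that $\dim Z\ge rd-j_1$.

We represent maps by polynomial vectors, and we also allow irreducible families of limits of such vectors. A family \emph{fills} a subvariety $Y$ of codimension $c$ if its main curves lie in $Y$ and their values at $j_{c+1}$ general points of $\PP^1$ dominate $Y^{j_{c+1}}$.

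\emph{Step 1: descent.} Suppose that the main curves lie in $Y$ but do not fill it. Let $n-c(j)$ be the transcendence degree of the value at the $j$-th general point over the previous values. Then $c(j)$ is nondecreasing and $c(j_{c+1})>c$. Let $c'>c$ be least such that $c'=n$ or $c(j_{c'+1})\le c'$. Fix general values at $j_{c'}$ points, and let $Z_0$ be a component of the resulting subfamily.

If $c'=n$, the main curve is constant on $Z_0$. Then $\dim Z_0\le rd/2+1$ by Remark~\ref{rema:basepoints}, which is too small. So $c'<n$, and $c(j)=c'$ for $j_{c'}\le j\le j_{c'+1}$. The graphs of the main curves of $Z_0$ sweep out a variety $\mathcal Y\subset X\times\PP^1$ of dimension $m+1$, where $m=n-c'$. They pass through $j=j_{c'+1}-j_{c'}$ general points of $\mathcal Y$.

We bound the degree $\beta'$ of a fiber of $\mathcal Y\to\PP^1$, as in \cite[V.2.9]{Kol96}. For large $l$, the bundle $\mathcal O(l,ld)$ has at least $(1+o(1))\beta'l^{m+1}d/m!$ sections on $\mathcal Y$. A section with multiplicity $3ld/j$ at $j-1$ general points vanishes on every graph through those points. These graphs are dense, so the section is zero. Counting conditions gives $\beta'=O(\theta_{c'+1}^{-m})$. We take $\beta$ larger than all these bounds.

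At the first descent, choose a general point $(y,t_0)\in\mathcal Y$ and translate $t_0$ to $0$. Restrict to vectors $x$ with $x(0)$ equal to a fixed representative of $y$. We keep this point $y\notin V_\beta$ at all later descents. Take the closure of the set of pairs $(w,x(wt))$ with $w\ne0$, and choose a component of its fiber over $w=0$. This component has the same dimension as the restricted family. Its main curves lie in a component of $\mathcal Y_0$ through $y$.

Each descent increases the codimension. Starting from $Y=X$, we therefore reach a family $Z'$ that fills a subvariety $Y\not\subset V_\beta$ of some codimension $c<n$. It satisfies $\dim Z'\ge\dim Z-O(j_c)$, and $\deg Y$ is bounded in terms of $\theta_{c+1}$.

\emph{Step 2: families that fill.} Let $d'$ be the degree of the general main curve of $Z'$. These main curves lie in a component of $\mathrm{Mor}_{d'}(\PP^1,Y)$, whose degree is at most exponential in $d$. Let $s$ be the lift to $\widetilde Y$ of its general member.

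The bundle $s^*T_{\widetilde Y}$ is generically globally generated. Otherwise, evaluation at $j_{c+1}$ points would have corank at least $j_{c+1}$, contradicting Lemma~\ref{lemm:sard} for large $p$. Hence $\rH^1(s^*T_{\widetilde Y})=0$. With Remark~\ref{rema:basepoints}, we obtain
\begin{equation}\label{eq:deficit}
\dim Z-O(j_c)\le rd-\tfrac r2(d-d')-(K_{\widetilde Y}+rH)\cdot s .
\end{equation}
The last intersection number is nonnegative, which proves (1).

Suppose that $c\ge1$. Then \eqref{eq:deficit} shows that $d-d'$ and $(K_{\widetilde Y}+rH)\cdot s$ are $O(j_c)$. If $Y$ were not an anticanonical conic, Proposition~\ref{prop:bounded}(2) would give rational functions on $\PP^1$ of degree $O(m_0j_c)$ taking general values at $j_{c+1}$ points. This is impossible, since $m_0$ depends only on $\theta_{c+1}$ and $\theta_c\ll\theta_{c+1}$. So $Y$ is an anticanonical conic $C$ through $y$. The main curves of $Z'$ form a family of covers $\varphi:\PP^1\to C$ of codimension $O(j_c)$.

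\emph{Step 3: the lift.} In the situation of (2), enlarge $Z$ to a component of the locus of maps that are not $\theta d$-free. This locus is defined by the existence of a nonzero vector in the cokernel of a matrix of size $O(d)$ with entries of bounded degree. Hence $\deg Z\le\mathsf C^d$. Evaluation at $j_1$ points has corank at least $j_1/2-1$. By Lemma~\ref{lemm:sard}, $Z$ does not fill $X$, so $c\ge1$.

It follows that, for the variety $\mathcal Y$ of the first descent, a general point of a general fiber lies on an anticanonical conic contained in that fiber. This conic is unique by Proposition~\ref{prop:bounded}(3). So the \'etale cover of Proposition~\ref{prop:general}(3) has a rational section over $\mathcal Y$, and a general member of $Z$ has a lift.

To bound its height, specialize this member, after reparametrization, to a general member $x=g\varphi$ of $Z'$. Let $\mathfrak d$ consist of $\infty$ and the roots of $g$, so $\#\mathfrak d=O(j_c)$. The ramification indices of $\varphi$ at the points of $\mathfrak d$ have sum $O(j_c)$. Indeed, a sum equal to $A$ imposes at least $\min(A,d')$ independent linear conditions on $\varphi$, and these conditions depend on $2\#\mathfrak d$ parameters.

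Choose a hyperplane section of $\mathcal H$ that misses the finitely many conics through $y$. Choose a form $G$ of bounded degree, with $G(y)\ne0$, that vanishes on its preimage in the universal curve. Evaluation is \'etale along $C$. By Zariski's main theorem, the specializing lifts therefore extend over $\PP^1\setminus\mathfrak d$, where they map to the point $[C]\in\mathcal H$. So all their intersections with the hyperplane specialize into $\mathfrak d$. The height is thus at most $\sum_{b\in\mathfrak d}\mathrm{ord}_bG(x)=O(j_c)\le\epsilon d$.

Finally, lifts specialize to members not contained in $V$, and their height does not increase.
\end{proof}

\subsection{The weighted compactification}

\noindent{\bf Setup:}
Let $F=\sum_{i\le h}t^iF_i$ with $X_\infty\in\mathcal U$, and let $a\in X_\infty\setminus V$. Points outside $V$ are normalized by $x_0=1$.

Put $F_w(\sigma,x)=w^hF(\sigma/w,x)$ and
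\[
\mathcal C_d=\{(w,f)\mid f=a\sigma^d+f_1\sigma^{d-1}+\dots+f_d,\ F_w(\sigma,f)=0\}.
\]
This is a cone, where $w$ has weight $1$ and $f_i$ has weight $i$. Its fiber $Q_d$ over $w=1$ is the open subset $w\ne0$ of the projective variety $(\mathcal C_d\setminus0)/\mathbb G_m$. The primitive vectors in $Q_d$ form $M_d$. Let $\overline M_d$ be its closure. The main curves on the boundary $w=0$ are rational curves on $X_\infty$ through $a$.

To $(w,f)$ we attach the following complex on $\PP^1$, in degrees $-1,0,1$:
\[
\mathcal O\xrightarrow{\ f\ }\mathcal O(d)^{n+2}\xrightarrow{\nabla F_w(f)}\mathcal O(ed+h).
\]
Let $\mathcal N$ be its middle cohomology and $\mathcal K$ its cokernel. The function
\[
\df_m(w,f)=\mathrm{length}(\mathcal K)+h^1(\mathcal N(-m))
\]
is the dimension of the first hypercohomology of the twisted complex, so it is upper semicontinuous. Multiplying $f$ by a polynomial of degree $\gamma$ adds $(e-1)\gamma$ to the length, and twists $\mathcal N$ modulo torsion by $\mathcal O(\gamma)$. If $w=0$ and $f$ is primitive, the length is $h$ and $\mathcal N=f^*T_{X_\infty}$.

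Let $\Omega$ be the finite set of anticanonical conics in $X_\infty$ through $a$.

\begin{prop}\label{prop:bad}
There is $\theta>0$ such that, for all $0<\kappa\le\theta/20$ and $0<\eta\le\kappa/(100n)$, there are $\beta$ and $p_0$ with the following property. If $p\ge p_0$, $a\notin V_\beta$ and $d$ is large, then $\dim\overline M_d\le(r+\eta)d$ and
\[
\mathcal B_d:=\{\xi\in\overline M_d\mid\df_{4\theta d}(\xi)>\kappa d/2\}=S_d\cup\bigcup_{C\in\Omega}\mathcal B_{d,C}.
\]
Here the sets on the right are closed, $\dim S_d\le rd-\kappa d/(10n)$, and $\mathcal B_{d,C}\cap\mathcal B_{d,C'}\subset S_d$ for $C\ne C'$. The decomposition is Galois equivariant.
\end{prop}

\begin{proof}
A point of $X_\infty\setminus V$ is determined up to finitely many choices by two distinct anticanonical conics through it. So if a curve through $a$ has two distinct lifts, its degree is bounded by a constant times the sum of their heights. Fix $\epsilon$ such that two lifts of height at most $\epsilon d$ force degree less than $d/2$. Let $5\theta$ be the constant that Proposition~\ref{prop:structure} attaches to $\epsilon$. We also apply that proposition with $\eta/2$ in place of $\epsilon$.

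Consider the boundary points $f=gs$ with $\deg g=\gamma$. By Remark~\ref{rema:basepoints}, they form a set of dimension at most $rd-r\gamma/2+\eta d/2+O(1)$. This bounds $\dim\overline M_d$. It also shows that the points with $\gamma\ge\kappa d/(3n)$ form a set of dimension at most $rd-\kappa d/(7n)$.

At every other boundary point of $\mathcal B_d$, the main curve is not $4\theta d$-free. By Proposition~\ref{prop:structure}(2), outside a set satisfying the same dimension bound, it has a lift of height at most $\epsilon d$. For $C\in\Omega$, let $Z_C$ be the closed set of boundary points whose main curve has such a lift through $(a,C)$. By the choice of $\epsilon$, the sets $Z_C\cap Z_{C'}$ also satisfy the dimension bound.

Let $\Gamma$ be a component of $\mathcal B_d$ of dimension greater than $rd-\kappa d/(10n)$. If $\Gamma$ is not contained in the boundary, its intersection with the boundary is connected in dimension $\dim\Gamma-2$, by Grothendieck's theorem \cite[XIII, 2.1]{SGA2}. In either case this intersection lies in exactly one $Z_C$. Let $\mathcal B_{d,C}$ be the union of the components attached to $C$. Cutting by $w=0$ gives $\dim(\mathcal B_{d,C}\cap\mathcal B_{d,C'})\le rd-\kappa d/(7n)+1$. Let $S_d$ be the union of these intersections and of the remaining components.
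\end{proof}

\section{A Lefschetz theorem}

\subsection{Setup}
We keep the hypotheses of Proposition~\ref{prop:bad}, with $\kappa$ small in terms of $n$ and $h$. A point of $\mathcal C_d$ is \emph{good} if $\df_{\theta d}\le\kappa d$. This is an open condition. At a good point we have $\mathrm{length}(\mathcal K)\le\kappa d$ and
\begin{equation}\label{eq:good}
\rH^1(\mathcal N(-10\kappa d))=0,
\end{equation}
because a nonzero $h^1$ on $\PP^1$ increases with each negative twist. Points of $\overline M_d$ that are not good lie in $\mathcal B_d$.

Let $\Sigma$ be the monic squarefree polynomial whose roots are the $t$ with $X_t\notin\mathcal U$. By N\'eron smoothening, some power $\Sigma^*$ of bounded degree has the following property: the sections in a given residue class modulo $\Sigma^*$, taken up to units, are the sections of a smooth model of $X$. Fix such a class. Fix also an integer $k$ with
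\begin{equation}\label{eq:k}
\frac{\kappa d}{200n^2}\le k\le\frac{\kappa d}{100n^2},
\end{equation}
a monic squarefree polynomial $E$ prime to $\Sigma$ with $\deg E\le k$, and a point of the fiber over each root of $E$. We call the residue class and these points the \emph{local conditions}.

Let $\mathbf B$ be the space of tuples $(b_j,y_j)_{1\le j\le k}$, where the $b_j\in\mathbb A^1$ are distinct and are not roots of $\Sigma E$, and $y_j\in X_{b_j}\setminus V$. Let $M\subset Q_d\times\mathbf B$ be the set where $x$ is good, primitive, satisfies the local conditions, and
\[
x(b_j)=u_jy_j\quad\text{for all }j,\qquad\text{where } u_j=x_0(b_j).
\]
By \eqref{eq:good}, $M$ is smooth of pure dimension $D=rd+k-n\deg E+O(1)$.

Let $W$ be the set of good points in the closure of $M$ in $Q_d\times\mathbf B$ that have the form
\[
x=s\prod_j(t-b_j)^{\delta_j},
\]
where $s$ is primitive and each nonzero $\delta_j$ satisfies $r\delta_j\le n+1$ and $s(b_j)\notin\Xi_{\delta_j}(y_j)$. Write $\jmath:M\to W$ for the inclusion. It is the complement of $\{\prod u_j=0\}$.

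\begin{lemm}\label{lemm:W}
\begin{enumerate}
\item $W$ is open in the closure of $M$. The stalk of $R\jmath_*\Ql$ at $x$ is
\[
\bigotimes_{\delta_j>0}\Ql^{\Theta_j}\otimes\rH^*(\mathbb G_m),
\]
where $\Theta_j$ is the finite fiber of $R_{\delta_j}(y_j)$ over $s(b_j)$.
\item Let $\Gamma$ be a component of $\{u_j=0\}$ in the closure of $M$. Assume that its general point is good and has no base point at a root of $\Sigma E$ or at $b_i$ for $i\ne j$. Then $\Gamma$ meets $W$.
\end{enumerate}
\end{lemm}

\begin{proof}
The closure of $M$ in the space of $k$-pointed stable sections maps properly onto its closure in $Q_d\times\mathbf B$, after restricting to the preimage of that open set. Over a point of $W$, the fiber consists of the combs with handle $s$ and one tooth from each $\Theta_j$. The handle is sufficiently free and the teeth are free. So these combs are smooth points without automorphisms, and the boundary has normal crossings there. Such combs form an open set. This proves (1).

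For (2), suppose that a general point $gs$ of $\Gamma$ has a base point of multiplicity $\delta$ at $b_j$, and other base points of total multiplicity $\gamma$. Let $\varrho$ be the dimension of the locus described by $s(b_j)$ when $(b_j,y_j)$ is fixed. Evaluation of $s$ at $b_j$ is smooth. With Remark~\ref{rema:basepoints}, this gives
\[
D-1=\dim\Gamma\le D-r\delta-r\gamma/2+\varrho .
\]
We have $\varrho\le n$, so $r\delta\le n+1$. Proposition~\ref{prop:general}(2) now gives $\gamma=0$ and $s(b_j)\notin\Xi_\delta(y_j)$.
\end{proof}

\subsection{The main theorem on \texorpdfstring{$W$}{W}}

\begin{theo}\label{theo:lefschetz}
For $i<k/2$ there is a decomposition
\[
\rH^i(W,\jmath_!\Ql)=\bigoplus_{C\in\Omega}\rH^i_C
\]
into $\mathfrak S_k$-stable subspaces. If all the data are defined over $\FF_q$, Frobenius permutes the summands as it permutes $\Omega$.
\end{theo}

Put $d_0=\lfloor d/2\rfloor$ and consider the cone over $\mathbf B$ given by
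\[
\widetilde{\mathcal C}=\{(w,f,v,b,y)\mid(w,f)\in\mathcal C_d,\ f(wb_j)=w^{d_0}v_jy_j\text{ for all }j\},
\]
where $v_j$ has weight $d-d_0$. Let $\mathsf P\to\mathbf B$ be its projectivization and let $\mathsf Z\subset\mathsf P$ be the locus $v=0$. Setting $w=1$ and $v=u$ gives an immersion $\iota:W\to\mathsf P$. Put $A=R\iota_*\jmath_!\Ql$. Then $A\in{}^pD^{\ge D}$.

\begin{prop}\label{prop:stalks}
The stalks of $A$ at good points of $\mathsf Z$ vanish in degrees less than $k/2$.
\end{prop}

\begin{proof}
A stalk on $\mathsf P$ is a direct summand of the stalk of the analogous complex on $\widetilde{\mathcal C}$, which we also call $A$. So we work at a good point $\xi\in\widetilde{\mathcal C}$ with $v=0$. It suffices to prove the vanishing there with $\FF_\ell$-coefficients.

\emph{Step 1: a local model.} Let $R(\sigma)$ be the monic polynomial obtained from $\Sigma^*E\prod(t-b_j)$ by multiplying all roots by $w$. Consider, at $\xi$, the roots of $R$ and the common zeros of the partial derivatives of $F_w$ along $f$. Choose general linear coordinates $x=(x',x'')$, with $x''$ a single coordinate. Then $\Delta=\partial F_w/\partial x''$ has, along $f$, the least order among the partial derivatives at each of these points and at $\infty$.

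Let $P$ be the monic factor of $\Delta(\sigma,f)$ supported at these points. It extends to a factor on an \'etale neighborhood of $\xi$. We have $\deg P\le\kappa d$ and $\deg P^2R\le3\kappa d$. Let $\mathfrak L$ be the affine scheme of tuples
\[
(w,v,b,y,P,\ x'\bmod P^2R,\ x''\bmod PR)
\]
such that $P\mid\Delta(\sigma,x)$, $P^2R\mid F_w(\sigma,x)$ and $x(wb_j)=w^{d_0}v_jy_j$. The first condition makes the second well defined. The neighborhood of $\xi$ maps to $\mathfrak L$. The smooth group $\mathbb G$ of units modulo $P^2R$ acts on $\mathfrak L$ by scaling $x$ and $v$.

We claim that the resulting map from the product of the neighborhood with $\mathbb G$ to $\mathfrak L$ is smooth at $(\xi,1)$. Write $f=(x'+P^2R\,z',\,x''+PR\,z'')$. Over $\mathfrak L$, the cone is cut out by the equation $F_w(\sigma,f)/P^2R=0$ in $(z',z'')$. The linearization of this equation is surjective as a map of sheaves on $\PP^1$, since $\Delta/P$ is a unit wherever all partial derivatives vanish.

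Let $\mathcal T'$ be its kernel. The cokernel on global sections is $\rH^1(\mathcal T')$. Put $m=\deg P^2R+1$. The sheaf $\mathcal T'$ contains $(\ker\nabla F_w)(-m)$ with finite colength. By \eqref{eq:good}, multiplication by $f$ therefore maps $\rH^1(\mathcal O(-m))$ onto $\rH^1(\mathcal T')$. The connecting homomorphism maps $\mathrm{Lie}(\mathbb G)$ onto $\rH^1(\mathcal O(-m))$. The composite is, up to sign, the derivative of the equation in the direction of $\mathbb G$. This proves the claim.

Near $\xi$, all base points are roots of $P$, and the conditions defining $M$ and $W$ are $\mathbb G$-invariant conditions on the image in $\mathfrak L$. By smooth base change, we may compute the stalk on $\mathfrak L$. The smoothness of $M$ and Lemma~\ref{lemm:W} descend to a neighborhood of the image of $\xi$.

Where $w\ne0$, we return to the variable $t=\sigma/w$. Suppose that $P$ has a factor $P_j$ such that $P_j(t)(t-b_j)$ is prime to the rest of $PR$. The Chinese remainder theorem then splits off, \'etale locally, a factor $\mathfrak L_j$ of $\mathfrak L$ with coordinates
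\[
(b_j,\,y_j,\,P_j,\ x'\bmod P_j^2(t-b_j),\ x''\bmod P_j(t-b_j)).
\]
Its equations are as above, with $F$ in place of $F_w$ and with $x(b_j)=u_jy_j$. They do not involve $w$. Let $M_j\subset W_j\subset\mathfrak L_j$ be the corresponding local versions of $M$ and $W$. Apply Lemma~\ref{lemm:W}(2) with general data free of base points in the other factors. It shows that $W_j$ meets every component of $\overline{M_j}\cap\{u_j=0\}$ that occurs in our neighborhood.

\emph{Step 2: points with $w\ne0$.} Split off one factor for each $j$. The stalk of $A$ is the tensor product of the stalks on the factors. Every local branch of $\overline{M_j}$ at our point contains a divisor on which $u_j=0$, so it meets $W_j\setminus M_j$. Hence the $j$-th factor has no cohomology in degree $0$, and the stalk vanishes below degree $k$.

\emph{Step 3: points with $w=0$.} Let $\mathbb K$ be the completed algebraic closure of $\Bbbk((w))$, and let $\mathcal V\subset\mathfrak L_{\mathbb K}^{\mathrm{an}}$ be the set of points reducing to $\xi$. The stalk of the nearby cycles of $A$ is $R\Gamma(\mathcal V,A)$ by \cite[\S3]{Ber96}. The stalk of $A$ is obtained from it by taking derived inertia invariants. So it suffices to prove the vanishing for $R\Gamma(\mathcal V,A)$.

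Let $\mathcal G$ be the extension by zero of $R\jmath_*\FF_\ell$ from the local version of $W$, and let $N$ be the dimension of its support in $\mathcal V$. By duality, we must show that
\begin{equation}\label{eq:top}
\rH^i_c(\mathcal V,\mathcal G)=0\quad\text{for }i>2N-k/2 .
\end{equation}

Let $\mathsf D_j$ be the residue disc $|t-b_j|<1$. Partition $\mathcal V$ into locally closed pieces according to the number of roots of $P$ in each $\mathsf D_j$. It suffices to treat one piece. Let $J$ be the set of $j$ for which this number is at most $400n^2$. By \eqref{eq:k}, $\#J\ge k/2$. For $j\in J$, split off the factor $P_j$ with roots in $\mathsf D_j$. This identifies the piece with a subset of $\mathfrak L_0\times\prod_{j\in J}\mathfrak L_j$, and $\mathcal G$ with an external tensor product. The coordinates in $\mathfrak L_j$ are integral, and the condition $|v_j|<1$ becomes $|u_j|<|w|^{d_0}$.

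Put $\rho=|w|^{3\kappa d}$. We claim that the piece is stable under changes of size less than $\rho$ in $\mathfrak L_j$ that preserve this inequality. Let $\mu$ be the part of $P^2R$, or of $PR$, with roots outside $\mathsf D_j$. Then $|\mu|\ge|w|^{\deg\mu}$ on $\mathsf D_j$. The global residue changes by $\mu c$, where $c$ has coefficients less than $\rho|w|^{-\deg\mu}$ as a polynomial in $t$. Since $\deg\mu+\deg c\le3\kappa d$, the coefficients of $\mu c$ as a polynomial in $\sigma$ are less than $1$. So the reduction is unchanged, which proves the claim.

The fibers of the piece over $\mathfrak L_0$ are therefore unions of products of sets
\[
\mathsf B_j=(\text{ball of radius }\rho\text{ in }\mathfrak L_j)\cap\{|u_j|<|w|^{d_0}\}.
\]
For $j\in J$, the varieties $\mathfrak L_j$ belong to a bounded family that depends only on $n$ and $h$. Let $\Lambda$ be the constant of Lemma~\ref{lemm:disc} for this family, and choose $\kappa$ so small that $d_0\ge3\Lambda\kappa d$. Then the closure in $\mathsf B_j$ of each connected component of $M_j\cap\mathsf B_j$ meets $\{u_j=0\}$. It does so in codimension one, so it meets $W_j\setminus M_j$. By Poincar\'e duality, the top degree compactly supported cohomology of the $j$-th factor of $\mathcal G$ on $\mathsf B_j$ vanishes.

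By the K\"unneth formula and Lemma~\ref{lemm:balls}, the top $\#J$ degrees vanish on each fiber over $\mathfrak L_0$. The factor of $\mathcal G$ on $\mathfrak L_0$ has its $i$-th cohomology sheaf supported in codimension at least $i$. The Leray spectral sequence now gives \eqref{eq:top}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:lefschetz}]
The complement $\mathsf P\setminus\mathsf Z$ is covered by $k$ open sets that are affine over $\mathbf B$, and $\dim\mathbf B=(n+1)k$. Artin vanishing gives
\[
\rH^i(W,\jmath_!\Ql)=\rH^i(\mathsf P,A)\cong\rH^i(\mathsf Z,A)\quad\text{for }i<D-(n+2)k-1 .
\]
Moreover, $A|_{\mathsf Z}\in{}^pD^{\ge D-k}$.

Let $\mathsf S\subset\mathsf Z$ be the closed set where $(w,f)$ is zero or lies over $S_d$. Its dimension is at most $rd-\kappa d/(10n)+(n+2)k$. By \eqref{eq:k}, this is less than $D-2k-1$. Removing $\mathsf S$ therefore does not change the cohomology in degrees at most $k$.

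On the support of $A$ in $\mathsf Z\setminus\mathsf S$, the points that are not good form disjoint closed sets $\mathsf Z_C$, lying over the sets $\mathcal B_{d,C}$. By Proposition~\ref{prop:stalks}, the complement of these sets has no cohomology below degree $k/2$. So for $i<k/2$,
\[
\rH^i(W,\jmath_!\Ql)\cong\bigoplus_{C\in\Omega}\rH^i_{\mathsf Z_C}(\mathsf Z\setminus\mathsf S,A).
\]
All the constructions are equivariant for $\mathfrak S_k$ and for the Galois group.
\end{proof}

\section{Homological sieve}

From now on, $F$ and $a$ are defined over $\FF_q$, and Frobenius has no fixed point on $\Omega$.

\subsection{Weights}
For $r\delta\le n+1$ and a section $s$, let $\mathcal T_\delta(s)$ be the space of triples $(b,y,g)$ with
\[
\Sigma(b)\ne0,\qquad y\in X_b\setminus V,\qquad g\in R_\delta(y),\qquad \mathrm{ev}(g)=s(b)\notin\Xi_\delta(y).
\]
The curves $g$ are free, so $\mathcal T_\delta(s)$ is smooth over the $b$-line of relative dimension $r\delta-1$. Let $N_0=N_0(n)$ bound the number of geometric components of its fibers. Then $\mathcal T_\delta(s)$ also has at most $N_0$ geometric components. Let $\mathcal T_0(s)$ be the set of $b$ with $\Sigma(b)\ne0$ and $s(b)\notin V$.

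Fix a multiset $\{\delta_1,\dots,\delta_k\}$ with sum $\gamma$ and with $l$ nonzero entries. For each ordering of it, take the open subset of $\prod\mathcal T_{\delta_j}(s)$ where the $b_j$ are distinct and are not roots of $E$. Let $Y(s)$ be the disjoint union of these sets. We equip it with the graded sheaf $\mathcal G=\bigotimes_{\delta_j>0}\rH^*(\mathbb G_m)$.

\begin{lemm}\label{lemm:weights}
The weights of $\rH^*_c(Y(s),\mathcal G)^{\mathfrak S_k}$ are at most $2k+2r\gamma-l+O(1)$.
\end{lemm}

\begin{proof}
Use the spectral sequence of the stratification by coincidences among the $b_j$ \cite[Theorem 3.3]{Petersen}. Its terms are tensor products over the blocks of a set partition. The $j$-th point can contribute weight at most $2+2r\delta_j$. Relative to this maximum, a block of size $m\ge2$ loses at least $2(m-1)\ge m$.

A singleton with $\delta_j>0$ loses at least $1$, unless it carries a top degree class of $\mathcal T_{\delta_j}(s)$ tensored with $\rH^1(\mathbb G_m)$. These classes have odd degree and span a space of dimension at most $(n+1)N_0$. So at most $(n+1)N_0$ of them occur in an $\mathfrak S_k$-invariant tensor.
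\end{proof}

\subsection{The sieve identity}
For a finite place $\mathfrak p\nmid\Sigma$ of degree $|\mathfrak p|$, put $q_{\mathfrak p}=q^{|\mathfrak p|}$. Let $a_{\delta,\mathfrak p}(s)$ be the number of points of the fiber of $\mathcal T_\delta(s)$ over the residue field of $\mathfrak p$, divided by $q_{\mathfrak p}^{r\delta-1}$. It is $O(1)$ and depends only on $s(\mathfrak p)$. Define
\[
A_{\mathfrak p}(s,T)=q_{\mathfrak p}^{-1}\Big(\mathbf 1_{s(\mathfrak p)\notin V}-(1-q_{\mathfrak p}^{-1})\sum_{0<r\delta\le n+1}a_{\delta,\mathfrak p}(s)T^{\delta|\mathfrak p|}\Big).
\]
Square brackets denote extraction of coefficients.

\begin{prop}\label{prop:sieve}
Let $k$ satisfy \eqref{eq:k}, let $\deg E\le k$, and let $\psi$ be a function of the values of $s$ at the places dividing $E$. Then
\[
\Big|\sum_{d'\le d}q^{-rd'}\sum_{s\in M_{d'}(\FF_q)}\psi(s)\,[z^kT^{d-d'}]\prod_{\mathfrak p\nmid\Sigma E}\big(1+z^{|\mathfrak p|}A_{\mathfrak p}(s,T)\big)\Big|\le\mathsf C^dq^{O(1)-k/8}\sup|\psi| .
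\]
\end{prop}

\begin{proof}
Fix local conditions over $\FF_q$, and put $\rH^i=\rH^i_c(W,R\jmath_*\Ql)^{\mathfrak S_k}$. For $i>2D-k/2$, Theorem~\ref{theo:lefschetz} and duality show that Frobenius has trace zero on each weight piece of $\rH^i$.

Stratify $W$ by the multiset of the $\delta_j$. By Lemma~\ref{lemm:W}(1), a stratum contributes the cohomology of $\mathcal G$ on the family of the spaces $Y(s)$. Here $s\in M_{d-\gamma}$ ranges over the sections that satisfy the local conditions and for which $s\prod(t-b_j)^{\delta_j}$ is good. This last condition does not depend on the $b_j$.

The contribution of a stratum to $\rH^i$ has weights at most $i+l$, by Deligne's theorem. It also has weights at most $2D-l+O(1)$, by Lemma~\ref{lemm:weights}. Averaging these bounds, the groups $\rH^i$ with $i\le2D-k/2$ have weights at most $\lambda=2D-k/4+O(1)$. So the alternating sum of the Frobenius eigenvalues of weight greater than $\lambda$ is zero.

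This sum remains zero if we enlarge each stratum by dropping the goodness condition. Indeed, $(e-1)\gamma<\kappa d/2$, so the added sections lie in $\mathcal B_{d-\gamma}$. Those in $S_{d-\gamma}$ contribute only weights at most $\lambda$, for dimension reasons. The others form disjoint pieces indexed by $\Omega$, which Frobenius permutes without fixed points.

By Lemma~\ref{lemm:betti}, the quotients of the enlarged strata by $\mathfrak S_k$ have total Betti number at most $\mathsf C^d$. To apply that lemma, stratify the parameter space of the triples $(b,y,g)$ into boundedly many affine pieces. Color each $b_j$ by its piece and by the degree of its class in $\rH^*(\mathbb G_m)$. The points of each color are the roots of a squarefree polynomial, and the remaining data are residues modulo these polynomials. There are only polynomially many choices for their degrees.

The trace formula now bounds the sum of the stalk traces over the $\FF_q$-points by $\mathsf C^dq^{\lambda/2}$. A tooth over $\mathfrak p$ contributes the factor $1-q_{\mathfrak p}$ to the stalk trace. Divide by $q^{rd+k}$, multiply by $\psi$, and sum over the at most $\mathsf C^dq^{n\deg E+O(1)}$ local conditions. This gives the stated inequality.
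\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem~\ref{theo:asymptotic}]
Put $\epsilon=1/(10(n+2))$. Fix $\kappa$ as required in Proposition~\ref{prop:stalks}, take $\eta=\epsilon\kappa/(400n^2)$ in Proposition~\ref{prop:bad}, and let $V'=V_\beta$. We may enlarge $p_0$, and hence $q$, in terms of these choices. Write $\nu(d)=q^{-rd}\#M_d(\FF_q)$. The degree and dimension bounds give $\nu(d)\le\mathsf C^{d+1}q^{\eta d+O(1)}$.

Let $L=N_0!$. Put $c_j=LN_0$ if $L\mid j$, and $c_j=0$ otherwise. Define
\[
B_{\mathfrak p}(T)=q_{\mathfrak p}^{-1}\Big(1-c_{|\mathfrak p|}\sum_{0<r\delta\le n+1}T^{\delta|\mathfrak p|}\Big).
\]
For a section $s$ of degree at most $d$, set
\[
\Phi_s(z,\zeta,T)=(1-z)\prod_{\mathfrak p\nmid\Sigma}\Big(1+z^{|\mathfrak p|}A_{\mathfrak p}(s,T)+\zeta^{|\mathfrak p|}\big(B_{\mathfrak p}(T)-A_{\mathfrak p}(s,T)\big)\Big).
\]

We first continue $\Phi_s$ analytically. Outside $O(d)$ points of the line, the components of the fibers of $\mathcal T_\delta(s)$ form a finite \'etale cover of degree at most $N_0$. This cover is tame, so it has genus $O(d)$. The Lang--Weil estimate on the fibers and Weil's bound for the cover give
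\[
jq^{-j}\sum_{|\mathfrak p|=j}a_{\delta,\mathfrak p}(s)=\sum_{o:\ \#o\,\mid\,j}\#o+O(dq^{-j/2}),
\]
where $o$ runs over the Frobenius orbits of geometric components of the cover. Also, $s(\mathfrak p)\in V$ only at places of total degree $O(d)$. Taking logarithms, we find
\[
\Phi_s=\exp(\Psi_s)\prod_\delta\frac{(1-(\zeta T^\delta)^L)^{N_0}}{\prod_o(1-(\zeta T^\delta)^{\#o})},
\]
where $\Psi_s$ is holomorphic and $O(d)$ on the polydisc of radius $q^\epsilon$. Each denominator divides its numerator. So $\Phi_s$ is holomorphic and bounded by $\mathsf C^d$ on this polydisc.

When $z=\zeta$, the product defining $\Phi_s$ does not depend on $s$. The same computation with $B_{\mathfrak p}$ gives
\[
\Phi_s(1,1,T)=G(T)P_0(T),\qquad P_0(T)=\prod_\delta(1-T^{\delta L})^{N_0},
\]
where $G$ is independent of $s$, and $G^{\pm1}$ is holomorphic and $O(1)$ for $|T|\le q^\epsilon$.

Take $k=\lceil\kappa d/(200n^2)\rceil$ and consider
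\[
\mathsf S(d)=\sum_{d'\le d}q^{-rd'}\sum_{s\in M_{d'}(\FF_q)}\ \sum_{i,j\le k}[z^i\zeta^jT^{d-d'}]\,\Phi_s .
\]
By Cauchy's estimate and the bound on $\nu$,
\[
\mathsf S(d)=[T^d]\Big(G(T)P_0(T)\sum_{d'}\nu(d')T^{d'}\Big)+O\big(\mathsf C^dq^{O(1)+\eta d-\epsilon k}\big).
\]

On the other hand, the sum over $i\le k$ cancels the factor $1-z$ and extracts the coefficient of $z^k$. Expanding in $\zeta$ then gives a sum over squarefree $E$ of degree at most $k$. The term indexed by $E$ is the product over $\mathfrak p\nmid\Sigma E$ in Proposition~\ref{prop:sieve}, multiplied by $\prod_{\mathfrak p\mid E}(B_{\mathfrak p}-A_{\mathfrak p})$. The latter is a polynomial in $T$ of degree at most $(n+1)k$. Its coefficients depend only on $s$ modulo $E$ and are at most $(\mathsf C/q)^{\deg E}$ in absolute value.

Our $k$ satisfies \eqref{eq:k} for every degree between $d-(n+1)k$ and $d$. Proposition~\ref{prop:sieve} therefore gives $|\mathsf S(d)|\le\mathsf C^dq^{O(1)-k/8}$.

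Since $q$ is large, the factors $\mathsf C^d$ can be absorbed. After division by $G$, the $d$-th coefficient of $P_0(T)\sum\nu(d)T^d$ is at most $q^{O(1)-\mathsf cd}$ for some $\mathsf c>0$. So $\sum\nu(d)T^d$ is meromorphic for $|T|\le q^{\mathsf c/2}$, with poles only at the zeros of $P_0$. The polar parts give the quasi-polynomial $\mathsf Q$, and Cauchy's estimate on $|T|=q^{\mathsf c/2}$ gives the error term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
After extending the constants and changing the coordinate on $\PP^1$, we may assume that $X_\infty\in\mathcal U$.

\emph{Step 1: the point $a$.} By Tsen's theorem there is a section over $\overline{\FF}_p$. Attaching very free curves in fibers and smoothing gives a free section $s_0$ of a smooth model \cite[II.7]{Kol96}. There is also a family of very free curves on $X_\infty$, starting at $s_0(\infty)$, whose evaluation at the other endpoint has geometrically irreducible generic fiber \cite[Proposition 3.2]{TX}.

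Extend the constants so that $s_0$ and this family are defined. If $r\le2$, also include the constant field of the Galois closure of the cover in Proposition~\ref{prop:general}(3). Its Galois group acts transitively on a set with at least two elements, so some element has no fixed point. By the Chebotarev density theorem, every sufficiently large extension $\FF_q$ has a point $a$ as in Theorem~\ref{theo:asymptotic} over which our family has a geometrically irreducible fiber. By Lang--Weil, a very free curve over $\FF_q$, of degree independent of $q$, joins $s_0(\infty)$ to $a$.

\emph{Step 2: $\mathsf Q$ is nonzero.} Replace this curve by a cover of large fixed degree and attach it to $s_0$. The result is a smooth $\FF_q$-point of the space of pointed stable sections through $a$. So $M_d$ has a geometrically irreducible component over $\FF_q$ of dimension $rd+O(1)$, for some large $d$ independent of $q$. For $q$ large, Lang--Weil gives $\nu(d)\ge\frac12q^{-O(1)}$.

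If $d$ was chosen large in terms of $n$ and $h$, this exceeds the error term in Theorem~\ref{theo:asymptotic}. Hence $\mathsf Q\ne0$. Since $\nu\ge0$, it follows that $\nu(d)$ is bounded below by a positive constant for all large $d$ in some arithmetic progression. We now fix $q$.

\emph{Step 3: closed subsets are negligible.} Let $G$ be a form that does not vanish on $X$. We show that $o(q^{rd})$ points of $M_d(\FF_q)$ satisfy $G=0$.

The sections with $\rH^1(\mathcal N(-2\theta d))\ne0$ lie in $\mathcal B_d$. For primitive vectors, $\mathcal K$ has bounded length. So this locus is defined by the existence of $O(1)$ independent vectors in a cokernel, and its components have total degree at most $\mathsf C^d$. For such a component $\Gamma$, the $\FF_q$-points lie in $\Gamma\cap\mathrm{Frob}(\Gamma)$, which is contained in $S_d$. By B\'ezout's theorem, these components contain at most $\mathsf C^dq^{rd-\kappa d/(10n)}$ rational points in total.

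For the other sections, choose a place $\mathfrak p$ of degree $\lfloor\theta d\rfloor$. Evaluation at $\mathfrak p$ has fibers of dimension at most $rd-n|\mathfrak p|+O(1)$ and degree at most $\mathsf C^d$. For large $d$, the equation $G=0$ leaves $O_G(q_{\mathfrak p}^{n-1})$ possible values of $s(\mathfrak p)$. So these sections number $O_G(\mathsf C^dq^{rd-\theta d+O(1)})$.

Both bounds are $o(q^{rd})$, since $q$ is large. Thus every nonempty open set $U$ contains $\gg q^{rd}$ points of height $q^{rd}$ for all large $d$ in our progression. This gives $\mathsf N(U,B)\gg B$.
\end{proof}

\end{document}
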